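\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Absolutely continuous spectrum of unimodular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Jacobi operators on unimodular random trees. We show that if the tree has one end, then the spectrum is almost surely purely singular. No independence, regularity or moment assumptions are placed on the coefficients. In particular, the result covers the adjacency operator of every one-ended local limit of finite trees. The proof rests on a theorem about real polynomials, which limits the size of an orthogonal family whose absolute values do not oscillate.

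For an arbitrary infinite unimodular tree, we show that the absolutely continuous spectrum has uniform multiplicity, equal to the number of ends. We also construct a one-ended unimodular tree with purely singular continuous spectrum, and a unimodular graph which is quasi-isometric to a one-ended tree but has absolutely continuous spectrum.
\end{abstract}

\section{Introduction}

A {\em Jacobi operator} on a connected locally finite graph $\Gamma$ is a real symmetric matrix $H = (H_{uv})$, indexed by the vertices, whose off-diagonal entries are non-zero precisely on the edges. The adjacency operator, the Laplacian and discrete Schr\"odinger operators are all of this form. We refer to the pair $(\Gamma, H)$ as a {\em network}. A random rooted network $(\Gamma, H, o)$ is {\em unimodular} if it obeys the mass transport principle:
\begin{equation}
\label{eq:mtp}
\mathbb{E} \sum_{u \in \Gamma} F(\Gamma, H, o, u) \, = \, \mathbb{E} \sum_{u \in \Gamma} F(\Gamma, H, u, o)
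\end{equation}
for every Borel function $F \ge 0$ on isomorphism classes of doubly rooted networks. Examples include ergodic Schr\"odinger operators on $\mathbb{Z}^d$, clusters of invariant percolations on Cayley graphs, and local limits of finite networks with a uniformly chosen root. For the general theory, see Aldous and Lyons \cite{AL}.

On a unimodular network, $H$ is almost surely essentially self-adjoint on the finitely supported functions (Lemma \ref{self-adjoint}). For $z$ in the upper half-plane $\mathbb{H}$, let $G(u,v;z)$ denote the matrix entries of $(H-z)^{-1}$. The {\em spectral measure} $\mu_u$ of a vertex $u$ and the density $\rho_u$ of its absolutely continuous part are given by
$$
G(u,u;z) = \int_{\mathbb{R}} \frac{d\mu_u(E)}{E - z}, \qquad \rho_u(E) = \frac{1}{\pi} \im G(u,u;E+i0).
$$
The absolutely continuous spectrum is carried by the set $\Sigma_{\rm ac} = \bigcup_u \{ \rho_u > 0 \}$, which is defined up to Lebesgue measure zero.

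We are interested in which unimodular trees can have absolutely continuous spectrum. An infinite unimodular tree has one, two or infinitely many ends \cite{AL}, and the three cases have rather different histories.

With infinitely many ends, absolutely continuous spectrum can survive a small amount of disorder. This was proved by A.~Klein \cite{klein} for the Anderson model on a regular tree, and by M.~Keller \cite{keller} and A.~Arras and C.~Bordenave \cite{AB} for various Galton-Watson trees.

The basic two-ended tree is $\mathbb{Z}$. Here, the theory of S.~Kotani \cite{kotani, simon} says that the operator is reflectionless on $\Sigma_{\rm ac}$, where it has multiplicity two \cite{DS}.

Less is known about one-ended trees, even though they arise as the limits of most models of finite random trees \cite{aldous, BES}. The closest result to ours is due to M.~Aizenman and S.~Warzel \cite{AW}, who showed that a Schr\"odinger operator on a one-ended tree has singular spectrum when the values of the potential are independent and have a common, sufficiently regular density. Their theorem does not apply to the adjacency operator or to correlated potentials. Nor can one simply drop the hypothesis on the potential, since the half-line is a one-ended tree whose adjacency operator is purely absolutely continuous. In another direction, C.~Bordenave, A.~Sen and B.~Vir\'ag \cite{BSV} showed that the expected spectral measure of the adjacency operator of a unimodular tree has a continuous part as soon as there are at least two ends. To our knowledge, it has remained open whether a one-ended unimodular tree can have absolutely continuous spectrum.

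\subsection{Trees with one end}

Our main theorem answers this question:

\begin{theorem}
\label{main-thm}
Let $(T, H, o)$ be a unimodular network, where $T$ is almost surely a tree with one end. Then, $H$ almost surely has purely singular spectrum.
\end{theorem}

In the language of function theory, the theorem says that $G(o,o;z)$ is an inner function of the upper half-plane. It applies, for instance, to the components of the uniform spanning forest of $\mathbb{Z}^d$, $d \ge 2$, which are one-ended by \cite{pemantle, BLPS}, equipped with any coefficients that are jointly stationary with the forest. It also applies to the local limits of uniform random trees, random recursive trees and preferential attachment trees. For finite trees, it has the following consequence:

\begin{corollary}
\label{finite-trees}
Suppose that a sequence of finite networks $(T_n, H_n)$, with uniformly chosen roots $o_n$, converges locally in distribution to a network on a one-ended tree. Let $G_n$ be the Green's function of $H_n$. For any positive sequence $\eta_n \to 0$,
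$$
\mathbb{E} \int_{\mathbb{R}} \sqrt{\im G_n(o_n, o_n; E + i\eta_n)} \, \frac{dE}{1+E^2} \, \to \, 0.
$$
\end{corollary}

Theorem \ref{main-thm} and Corollary \ref{finite-trees} will be proved in Section \ref{sec:one-end}.

\begin{remark}
(i) One cannot improve ``singular'' to ``pure point.'' In Appendix \ref{sec:sc-example}, we give a one-ended unimodular tree of maximal degree 3 whose adjacency operator is purely singular continuous.

(ii) The proof only uses that the root is separated from infinity by infinitely many cut vertices, see Theorem \ref{pinched-thm}. However, as we show in Appendix \ref{sec:qi-example}, it is not enough for the graph to be quasi-isometric to a one-ended tree.

(iii) The theorem concerns the random measure $\mu_o$ and not its expectation. The latter can be absolutely continuous, as happens for independent potentials with a bounded density.
\end{remark}

\subsection{Trees with several ends}

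A tree with two ends contains a unique bi-infinite path, which we call the {\em spine}. The next theorem places Theorem \ref{main-thm} in a general picture:

\begin{theorem}
\label{multiplicity-thm}
Let $(T, H, o)$ be a unimodular network, where $T$ is almost surely an infinite tree. The following statements hold almost surely:

{\em (i)} If $T$ has two ends, then $H$ is reflectionless: $\re G(x,x;E+i0) = 0$ for every vertex $x$ on the spine and a.e.~$E \in \Sigma_{\rm ac}$.

{\em (ii)} At a.e.~$E \in \Sigma_{\rm ac}$, the multiplicity of the absolutely continuous spectrum is equal to the number of ends of $T$.
\end{theorem}

Thus, on a unimodular tree, the multiplicity of the absolutely continuous spectrum can only be $0$, $2$ or $\infty$. Part (i) extends Kotani's theorem. Its proof, given in Section \ref{sec:two-ends}, adapts the value distribution method of S.~Breimesser and D.~Pearson \cite{BP} and C.~Remling \cite{remling}. Part (ii) will be proved in Section \ref{sec:multiplicity}.

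\subsection{Real polynomials}

The main ingredient in the proof of Theorem \ref{main-thm} does not mention graphs:

\begin{theorem}
\label{polynomial-thm}
Let $\mathcal K \subset L^2(\mathbb{R})$ be a compact set which does not contain $0$. For every $\delta > 0$, there exists an $N_0 = N_0(\mathcal K, \delta)$ with the following property. Suppose that $N \ge N_0$, that $p_1, \dots, p_M$ are real polynomials of degree at most $N$ and that $W \ge 0$ is a measurable function. If the functions $\psi_j = p_j W$ satisfy $|\psi_j| \in \mathcal K$ and
\begin{equation}
\label{eq:bessel}
\int_{\mathbb{R}} \Bigl ( \sum_{j=1}^M c_j \psi_j(x) \Bigr )^2 dx \, \le \, \sum_{j=1}^M c_j^2, \qquad c \in \mathbb{R}^M,
\end{equation}
then $M \le \delta N$.
\end{theorem}

Informally, the connection with trees is as follows. On a branch with $N$ vertices, the generalized eigenfunction of $H$ is given by $N$ real polynomials in the energy times a common weight. These functions satisfy (\ref{eq:bessel}), and their squares are the densities $\rho_u$. If there is absolutely continuous spectrum, then unimodularity forces a definite proportion of the $\sqrt{\rho_u}$ to lie in a fixed compact set which avoids $0$. On the other hand, (\ref{eq:bessel}) forces the relative signs to change on the scale $1/N$. Theorem \ref{polynomial-thm} says that polynomials of degree $N$ cannot change sign this often without the oscillation showing up in their absolute values.

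\begin{remark}
It is essential that the polynomials are real. If $p_j = (x-i)^j (x+i)^{N-j}$ and $W = \pi^{-1/2} |x+i|^{-N-1}$, then $\psi_0, \dots, \psi_N$ are orthonormal, while $|\psi_j| = \pi^{-1/2} |x+i|^{-1}$ depends on neither $j$ nor $N$.
\end{remark}

\section{Unimodular networks}

In this section, we collect three standard facts. The first is \cite[Lemma 2.3]{AL}:

\begin{lemma}
\label{root-lemma}
In a unimodular network, a Borel property which almost surely holds at the root almost surely holds at every vertex.
\end{lemma}

The second comes from the theory of operators affiliated with a finite von Neumann algebra, see \cite[Section 5]{AL} and \cite{bordenave}. As we make no assumptions on the size of the coefficients, we include the argument.

\begin{lemma}
\label{self-adjoint}
In a unimodular network, $H$ is almost surely essentially self-adjoint on the finitely supported functions.
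\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto the space of $\ell^2$ solutions of $Hf = if$. Since $H$ is real, it suffices to show that $P = 0$. Set $B = \{ u : \sum_v |H_{uv}| > n \}$. By the Schur test, the restriction of $H$ to $\Gamma \setminus B$ is a bounded self-adjoint operator, so a function in the range of $P$ which vanishes on $B$ is identically zero. Therefore, the partial isometry $V$ in the polar decomposition of $1_B P$ satisfies $V^*V = P$ and $VV^* \le 1_B$. Applying (\ref{eq:mtp}) to $|V_{uv}|^2$, we get
$$
\mathbb{E}\, P_{oo} \, = \, \mathbb{E} \sum_u |V_{uo}|^2 \, = \, \mathbb{E} \sum_u |V_{ou}|^2 \, \le \, \mathbb{P}(o \in B).
$$
The right hand side tends to $0$ as $n \to \infty$. By Lemma \ref{root-lemma}, $P = 0$.
\end{proof}

A sequence of rooted networks {\em converges locally} if for every $r$, the balls of radius $r$ around the roots can eventually be identified with the corresponding ball in the limit, in such a way that the matrix entries converge.

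\begin{lemma}
\label{green-convergence}
Suppose that finite rooted networks $(\Gamma_n, H_n, o)$ converge locally to $(\Gamma, H, o)$, where $H$ is essentially self-adjoint. Then, $G_n(o,o;z) \to G(o,o;z)$ for every $z \in \mathbb{H}$. This remains true if the diagonal entries of $H_n$ are allowed to have negative imaginary parts.
\end{lemma}

\begin{proof}
Given $\varepsilon > 0$, pick a finitely supported function $f$ with $\| (H-z)f - \delta_o \| < \varepsilon$. For large $n$, we may view $f$ as a function on $\Gamma_n$, where $\| (H_n-z)f - \delta_o \| < \varepsilon$. Both resolvents have norm at most $1/\im z$, so $G(o,o;z)$ and $G_n(o,o;z)$ are both within $\varepsilon/\im z$ of $f(o)$.
\end{proof}

Taking $\Gamma_n$ to be the ball of radius $n$ shows that $G(o,o;z)$ is a measurable function of the network. Hence, $\rho_o(E)$ is jointly measurable in the network and the energy, and $\sqrt{\rho_o}$ is a random element of $L^2(\mathbb{R})$.

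\section{Real polynomials}
\label{sec:polynomials}

In this section, we prove Theorem \ref{polynomial-thm}. We examine the functions $\psi_j$ on intervals whose length is a large multiple of $1/N$. This is the scale on which Avila, Last and Simon \cite{ALS} studied the zeros of orthogonal polynomials in the absolutely continuous spectrum.

\subsection{Rigidity of signs}

For a non-zero polynomial $p$ and an interval $I \subset \mathbb{R}$ with center $x_I$, we measure the number of zeros of $p$ near $I$ by
$$
D(p, I) = \sum_{p(\zeta) = 0} \frac{|I|^2}{|I|^2 + |\zeta - x_I|^2},
$$
where the sum runs over all complex zeros, counted with multiplicity. Since $\sum_{k \in \mathbb{Z}} (1 + (x-k)^2)^{-1} \le 1 + \pi$ for all real $x$, for any partition of the real line into intervals of equal length, we have
\begin{equation}
\label{eq:zero-count}
\sum_I D(p, I) \le 5 \deg p.
\end{equation}

\begin{lemma}
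\label{sign-lemma}
For every $A > 0$, there exists an $\varepsilon > 0$ with the following property. Let $\varphi_1 = p_1 W$ and $\varphi_2 = p_2 W$, where $p_1, p_2$ are non-zero real polynomials and $W \ge 0$ is a measurable function on an interval $I$. If
$$
D(p_j, I) \le A \qquad \text{and} \qquad \fint_I \bigl ( |\varphi_j| - 1 \bigr )^2 dx \le \varepsilon^2, \qquad j = 1, 2,
$$
then $\bigl | \fint_I \varphi_1 \varphi_2 \, dx \bigr | \ge 1/2$.
\end{lemma}

\begin{proof}
After an affine change of variable, $I = [-1/2, 1/2]$. If the lemma fails for some $A$, then there are functions $\varphi_{j,n} = p_{j,n} W_n$ with $D(p_{j,n}, I) \le A$ such that $|\varphi_{j,n}| \to 1$ in $L^2(I)$ but $|\int_I \varphi_{1,n} \varphi_{2,n}| < 1/2$. Let $R_n = p_{1,n}/p_{2,n}$. Passing to a subsequence, we may assume that $|R_n| \to 1$ a.e.~on $I$.

\medskip

{\em Step 1. Factorization.} Write $R_n = Q_n S_n$, where $Q_n$ is the quotient of the monic polynomials formed from the zeros of $p_{1,n}$ and $p_{2,n}$ in $\{ |\zeta| \le 2 \}$. Each of these zeros contributes at least $1/5$ to $D$, so the numerator and denominator of $Q_n$ have degree at most $5A$. Both $Q_n$ and $S_n$ are real. As $S_n$ has no zeros or poles in the unit disk $\mathbb{D}$, we have $S_n = \pm e^{s_n}$, where $s_n$ is holomorphic in $\mathbb{D}$ and real on $(-1,1)$.

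If $|z| < 1$ and $|\zeta| > 2$, then $|z - \zeta|^2 \ge (|\zeta| - 1)^2 \ge (1 + |\zeta|^2)/5$. Summing over the zeros of both polynomials, we obtain
$$
|s_n''(z)| \, \le \, \sum_{|\zeta| > 2} \frac{1}{|z - \zeta|^2} \, \le \, 10 A, \qquad z \in \mathbb{D}.
$$
Consequently,
$$
R_n(z) = \pm \, Q_n(z) \exp \bigl ( \alpha_n + \beta_n z + r_n(z) \bigr ),
$$
where $\alpha_n, \beta_n \in \mathbb{R}$ and $|r_n| \le 5A$ in $\mathbb{D}$.

\medskip

{\em Step 2. Passing to the limit.} Along a further subsequence, the sign $\pm$ is constant, $r_n$ converges locally uniformly in $\mathbb{D}$, and the numerators and denominators of $Q_n$ converge to monic polynomials. Since $\log |R_n(x)| \to 0$ for a.e.~$x \in I$, the sequence $\alpha_n + \beta_n x$ has a finite limit for a.e.~$x \in I$. It follows that $\alpha_n$ and $\beta_n$ converge.

Thus, outside a finite set, $R_n$ converges to a meromorphic function $R$ on $\mathbb{D}$ which is real on $I$. As $R^2 = 1$ a.e.~on $I$, either $R \equiv 1$ or $R \equiv -1$. In particular, $\sign R_n$ converges a.e.~on $I$ to a constant. Since $|\varphi_{1,n} \varphi_{2,n}| \to 1$ in $L^1(I)$,
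$$
\int_I \varphi_{1,n} \varphi_{2,n} \, dx \, = \, \int_I (\sign R_n) \, |\varphi_{1,n} \varphi_{2,n}| \, dx \, \to \, \pm 1,
$$
which is a contradiction.
\end{proof}

\subsection{Counting good intervals}

\begin{proof}[Proof of Theorem \ref{polynomial-thm}]
We may assume that $\mathcal K$ consists of non-negative functions.

\medskip

{\em Step 1. Two consequences of compactness.} There exist $\tau > 0$ and $L \ge 2$, depending only on $\mathcal K$, such that
\begin{equation}
\label{eq:uniform-size}
\bigl | \{ x \in [-L, L] : f(x) \ge 2\tau \} \bigr | \ge 2\tau, \qquad f \in \mathcal K.
\end{equation}
Indeed, any single $f_0 \in \mathcal K$ satisfies this inequality with $3\tau$ in place of $2\tau$, for suitable $\tau$ and $L$. By Chebyshev's inequality, (\ref{eq:uniform-size}) then holds whenever $\| f - f_0 \|^2 < \tau^3$, and finitely many such balls cover $\mathcal K$.

For $\ell > 0$, let $\Pi_\ell$ be the operator which averages a function over the intervals $[k\ell, (k+1)\ell)$, $k \in \mathbb{Z}$. The operators $\Pi_\ell$ are contractions of $L^2(\mathbb{R})$ which converge strongly to the identity, so
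$$
\omega(\ell) \, := \, \sup_{f \in \mathcal K} \| f - \Pi_\ell f \| \, \to \, 0, \qquad \text{as } \ell \to 0.
$$

\medskip

{\em Step 2. Good intervals.} Set $s = 12L/(\tau^6 \delta)$ and $A = 10 s/\tau$, and let $\varepsilon = \varepsilon(A)$ be given by Lemma \ref{sign-lemma}. Note that these constants do not depend on $N$. We take $\ell = s/N$ and assume that $N$ is so large that
$$
\ell \le 1 \qquad \text{and} \qquad \frac{\omega(\ell)^2}{\tau^2} + \frac{\omega(\ell)^2}{\varepsilon^2 \tau^2} \le \frac{\tau}{2}.
$$
Let $\mathcal I$ be the collection of intervals $[k\ell, (k+1)\ell)$ which meet $[-L, L]$. There are at most $3L/\ell$ of them. Denote the average of $|\psi_j|$ over $I$ by $a_{j,I}$. We say that $I \in \mathcal I$ is {\em good for} $j$ if
$$
\text{(a) } a_{j,I} \ge \tau, \qquad \text{(b) } \fint_I \bigl ( |\psi_j| - a_{j,I} \bigr )^2 dx \le \varepsilon^2 \tau^2, \qquad \text{(c) } D(p_j, I) \le A.
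$$

Fix $j$ and consider the set in (\ref{eq:uniform-size}) for $f = |\psi_j|$. On the part of this set which lies in intervals that fail (a), we have $f - \Pi_\ell f > \tau$, so this part has measure at most $\omega(\ell)^2/\tau^2$. The intervals that fail (b) have total length at most $\omega(\ell)^2/(\varepsilon\tau)^2$. By (\ref{eq:zero-count}), the intervals that fail (c) have total length at most $5N\ell/A = \tau/2$. Hence, the intervals that are good for $j$ have total length at least $\tau$. If $n_I$ is the number of indices for which $I$ is good, then
\begin{equation}
\label{eq:first-moment}
\sum_{I \in \mathcal I} n_I \ge \frac{\tau M}{\ell}.
\end{equation}

\medskip

{\em Step 3. Gram matrices.} For $I \in \mathcal I$, form the $M \times M$ matrix $X^I$ with entries $X^I_{jk} = \int_I \psi_j \psi_k \, dx$. By (\ref{eq:bessel}), its eigenvalues lie in $[0,1]$. If $I$ is good for both $j$ and $k$, then Lemma \ref{sign-lemma}, applied to $\psi_j/a_{j,I}$ and $\psi_k/a_{k,I}$, gives $|X^I_{jk}| \ge \tau^2 \ell/2$. Therefore,
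$$
n_I^2 \cdot \frac{\tau^4 \ell^2}{4} \, \le \, \sum_{j,k} (X^I_{jk})^2 \, = \, \tr \, (X^I)^2 \, \le \, \tr X^I.
$$
Since $\sum_I \tr X^I \le \sum_j \| \psi_j \|^2 \le M$, we get $\sum_I n_I^2 \le 4M/(\tau^4 \ell^2)$. Together with (\ref{eq:first-moment}) and the Cauchy-Schwarz inequality, this yields
$$
\frac{\tau^2 M^2}{\ell^2} \, \le \, \frac{3L}{\ell} \cdot \frac{4M}{\tau^4 \ell^2}.
$$
In other words, $M \le 12L/(\tau^6 \ell) = \delta N$.
\end{proof}

\section{Trees with one end}
\label{sec:one-end}

In this section, we prove Theorem \ref{main-thm} and Corollary \ref{finite-trees}. For a vertex $v$ of an infinite connected locally finite graph $\Gamma$, let $\Lambda_v$ be the union of the finite components of $\Gamma \setminus \{ v \}$. We call $\Lambda_v$ the {\em pocket} at $v$. It is a finite set, and every edge which leaves it ends at $v$. We say that $\Gamma$ is {\em pinched} if every vertex belongs to $\Lambda_v$ for infinitely many $v$. A one-ended tree is pinched, since $u \in \Lambda_v$ for every $v \ne u$ on the ray from $u$ to the end. Hence, Theorem \ref{main-thm} is a special case of the following statement:

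\begin{theorem}
\label{pinched-thm}
Let $(\Gamma, H, o)$ be a unimodular network, where $\Gamma$ is almost surely pinched. Then, $H$ almost surely has purely singular spectrum.
\end{theorem}

\subsection{Spectral densities in a pocket}

We begin with a deterministic estimate:

\begin{lemma}
\label{pocket-lemma}
Let $\mathcal K$, $\delta$ and $N_0$ be as in Theorem \ref{polynomial-thm}. Suppose that $H$ is essentially self-adjoint and $\Lambda = \Lambda_v$ is a pocket with at least $N_0$ vertices. Then,
$$
\# \bigl \{ u \in \Lambda : \sqrt{\rho_u} \in \mathcal K \bigr \} \le \delta \, |\Lambda|.
$$
\end{lemma}

\begin{proof}
Let $H_\Lambda$ be the restriction of $H$ to $\Lambda$ and $G_\Lambda$ be its Green's function. Define the vectors $b = (H_{uv})_{u \in \Lambda}$ and $g(z) = -(H_\Lambda - z)^{-1} b$. By Cramer's rule,
$$
g_u(z) = \frac{p_u(z)}{\det (H_\Lambda - z)}, \qquad u \in \Lambda,
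$$
where the $p_u$ are real polynomials of degree less than $|\Lambda|$.

For any vertex $w$, the function $f = G(\cdot, w; z)$ solves $(H - z) f = \delta_w$. On $\Lambda$, this equation reads $(H_\Lambda - z) f|_\Lambda + f(v) \, b = \delta_w|_\Lambda$. Taking $w = v$ gives $G(u,v;z) = g_u(z) G(v,v;z)$ for $u \in \Lambda$. Taking $w \in \Lambda$ and using the symmetry of $G$, we get
$$
G(u,w;z) = G_\Lambda(u,w;z) + g_u(z) g_w(z) G(v,v;z), \qquad u, w \in \Lambda.
$$
The functions $G_\Lambda$ and $g_u$ are rational and real on the real line. Taking imaginary parts of the boundary values, we see that for any $c \in \mathbb{R}^\Lambda$, the absolutely continuous part of the spectral measure of the vector $\sum c_u \delta_u$ has density
$$
\Bigl ( \sum_{u \in \Lambda} c_u \, p_u(E) W(E) \Bigr )^2, \qquad \text{where } W(E) = \frac{\sqrt{\rho_v(E)}}{|\det (H_\Lambda - E)|}.
$$
In particular, $|p_u W| = \sqrt{\rho_u}$. As the spectral measure has total mass $\sum c_u^2$, the functions $p_u W$ satisfy (\ref{eq:bessel}). It remains to apply Theorem \ref{polynomial-thm} with $N = |\Lambda|$ to those $u$ for which $\sqrt{\rho_u} \in \mathcal K$.
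\end{proof}

\subsection{Averaging over pockets}

In order to use the mass transport principle, we need to know that any two pockets are either nested or disjoint:

\begin{lemma}
\label{nested-lemma}
If $v \ne w$ and $\Lambda_v \cap \Lambda_w \ne \emptyset$, then one of the two pockets is strictly contained in the other.
\end{lemma}

\begin{proof}
Take an infinite simple path which starts at a vertex $x \in \Lambda_v \cap \Lambda_w$. It must visit both $v$ and $w$, say in this order. The part of the path from $x$ to $v$ avoids $w$, so $v \in \Lambda_w$. The part of the path from $w$ onwards avoids $v$, so $w \notin \Lambda_v$. Thus, $\Lambda_v \cup \{ v \}$ is a connected set which avoids $w$ and meets $\Lambda_w$. It is therefore contained in $\Lambda_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinched-thm}]
By Lemma \ref{root-lemma}, it is enough to show that $\rho_o = 0$ almost surely. Suppose that this is not the case. Since a finite Borel measure on the Polish space $L^2(\mathbb{R}) \setminus \{ 0 \}$ is tight, there is a compact set $\mathcal K \subset L^2(\mathbb{R}) \setminus \{ 0 \}$ with $\mathbb{P}(\sqrt{\rho_o} \in \mathcal K) > 0$.

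For $n \ge 1$, let $\Lambda^n(u)$ be the largest pocket with at most $n$ vertices which contains $u$. If there is no such pocket, we set $\Lambda^n(u) = \emptyset$. By Lemma \ref{nested-lemma}, $\Lambda^n(u)$ is well-defined and $\Lambda^n(w) = \Lambda^n(u)$ for all $w \in \Lambda^n(u)$. As $\Gamma$ is pinched, $|\Lambda^n(o)| \to \infty$ as $n \to \infty$.

Let each vertex $u$ with $\sqrt{\rho_u} \in \mathcal K$ and $\Lambda^n(u) \ne \emptyset$ spread a unit mass evenly over $\Lambda^n(u)$. The mass transport principle gives
$$
\mathbb{P} \bigl ( \sqrt{\rho_o} \in \mathcal K, \ \Lambda^n(o) \ne \emptyset \bigr ) \, = \, \mathbb{E} \biggl [ \frac{\# \{ u \in \Lambda^n(o) : \sqrt{\rho_u} \in \mathcal K \}}{|\Lambda^n(o)|} \biggr ],
$$
where $0/0$ is interpreted as $0$. As $n \to \infty$, the left hand side tends to $\mathbb{P}(\sqrt{\rho_o} \in \mathcal K) > 0$. By Lemma \ref{pocket-lemma} and bounded convergence, the right hand side tends to $0$. This contradiction proves the theorem.
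\end{proof}

\subsection{Finite trees}

\begin{proof}[Proof of Corollary \ref{finite-trees}]
Write $U_n(z) = \im G_n(o_n, o_n; z)$ and $U(z) = \im G(o,o;z)$, and let $P_y(E) = \frac{1}{\pi} \cdot \frac{y}{E^2 + y^2}$ be the Poisson kernel. Fix $0 < y < 1$. When $\eta_n < y$, the function $U_n(\cdot + iy)$ is the convolution of $U_n(\cdot + i\eta_n)$ with $P_{y - \eta_n}$. By Jensen's inequality and the bound $P_1 * P_{y - \eta_n} = P_{1 + y - \eta_n} \ge P_1/2$,
$$
\frac{1}{2} \int_{\mathbb{R}} \sqrt{U_n(E + i\eta_n)} \, P_1(E) \, dE \, \le \, \int_{\mathbb{R}} \sqrt{U_n(E + iy)} \, P_1(E) \, dE.
$$
Since $U_n(E + iy) \le 1/y$, Lemma \ref{green-convergence} shows that the expectation of the right hand side converges to
\begin{equation}
\label{eq:limit-integral}
\mathbb{E} \int_{\mathbb{R}} \sqrt{U(E + iy)} \, P_1(E) \, dE.
\end{equation}
The limiting network is unimodular, so by Theorem \ref{main-thm}, almost surely $U(E + iy) \to 0$ as $y \to 0$ for a.e.~$E$. The integrands in (\ref{eq:limit-integral}) are uniformly integrable because $\int U(E + iy) P_1(E) \, dE = U(i + iy) \le 1$. Hence, (\ref{eq:limit-integral}) tends to $0$ as $y \to 0$.
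\end{proof}

\section{Trees with two ends}
\label{sec:two-ends}

In this section, we recall the recursion for Green's functions on a tree and use it to prove Theorem \ref{multiplicity-thm}(i).

\subsection{Weyl functions}

Let $H$ be an essentially self-adjoint Jacobi operator on a tree $T$. For a directed edge $u \to v$, let $T_{u \to v}$ be the component of $v$ after the edge is deleted. As deleting an edge is a bounded perturbation, the restriction of $H$ to $T_{u \to v}$ is essentially self-adjoint. The {\em Weyl function} $m_{u \to v}: \mathbb{H} \to \mathbb{H}$ is the Green's function of this restriction at $(v,v)$. If $f \in \ell^2(T)$ satisfies $Hf = zf$ at all vertices of $T_{u \to v}$, then $f(v) = -H_{uv} \, m_{u \to v}(z) f(u)$. From here, one obtains the recursion
\begin{equation}
\label{eq:recursion}
-\frac{1}{m_{u \to v}(z)} \, = \, z - H_{vv} + \sum_{w \sim v, \, w \ne u} H_{vw}^2 \, m_{v \to w}(z).
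\end{equation}
In the same way, for a finite connected set $S \subset T$,
\begin{equation}
\label{eq:block}
\bigl ( G(u,v;z) \bigr )_{u, v \in S} \, = \, \bigl ( H_S - z - \Theta_S(z) \bigr )^{-1},
\end{equation}
where $\Theta_S$ is the diagonal matrix with entries $\sum_{w \sim u, \, w \notin S} H_{uw}^2 \, m_{u \to w}$, $u \in S$.

For a.e.~$E \in \mathbb{R}$, all the functions $G(u,v;z)$ have finite boundary values and all the Weyl functions have finite non-zero boundary values. Below, we only consider such energies, and write $E$ instead of $E + i0$.

\subsection{The reflectionless identity}

Suppose that $T$ has two ends. Label the spine by $(x_n)_{n \in \mathbb{Z}}$, write $a_n = H_{x_n x_{n+1}}$ and set
$$
h_n^+ = a_n^2 \, m_{x_n \to x_{n+1}}, \qquad h_n^- = -\frac{1}{m_{x_{n+1} \to x_n}}, \qquad q_n = z - H_{x_n x_n} + \sum_w H_{x_n w}^2 \, m_{x_n \to w},
$$
where the sum is over the neighbours of $x_n$ which are not on the spine. The branches in this sum are finite, so $q_n$ is a real rational function which maps $\mathbb{H}$ to itself. By (\ref{eq:recursion}) and (\ref{eq:block}),
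\begin{equation}
\label{eq:spine-green}
G(x_n, x_n; z) = -\frac{1}{h_n^-(z) + h_n^+(z)},
\end{equation}
and the M\"obius transformation $\beta \mapsto q_n(z) - a_{n-1}^2/\beta$ takes $h^-_{n-1}(z)$ to $h^-_n(z)$ and $-h^+_{n-1}(z)$ to $-h^+_n(z)$. Let $\Phi_n^z$ be the composition of these transformations which leads from the index $-n$ to the index $0$. For real $E$ outside a countable set, all the maps $\Phi_n^E$ are automorphisms of $\mathbb{H}$.

\begin{lemma}
\label{reflectionless-lemma}
Let $(T, H, o)$ be a unimodular network on a two-ended tree. Almost surely, for every labelling of the spine,
$$
h_0^-(E) = - \overline{h_0^+(E)} \qquad \text{for a.e.~$E$ with } \im h_0^+(E) > 0.
$$
\end{lemma}

\begin{proof}
{\em Step 1. Recurrence.} By Lemma \ref{root-lemma}, the root lies on the spine with positive probability, and it suffices to treat the two labellings with $x_0 = o$. We condition on this event and pick one of the two labellings by tossing a fair coin. The law of the labelled network is invariant under $n \mapsto -n$ by construction. It is also invariant under $n \mapsto 1 - n$, as one sees by applying (\ref{eq:mtp}) to functions supported on pairs of adjacent vertices of the spine. It is therefore invariant under the shift.

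The boundary values of $h_n^+$ thus form a stationary sequence in the space of measurable functions on $\mathbb{R}$, which is separable and metrizable for local convergence in measure. By the Poincar\'e recurrence theorem, almost surely there is a sequence $n_k \to \infty$ such that $h^+_{-n_k} \to h_0^+$ locally in measure. From now on, we fix a network with this property.

\medskip

{\em Step 2. Constant boundary conditions.} Let $\gamma \in \mathbb{H}$. Consider the finite tree which consists of $x_{-n+1}, \dots, x_0$ and their finite branches, with $a_{-n}^2/\gamma$ added to the diagonal entry at $x_{-n+1}$. Its Green's function at $(x_0, x_0)$ is $-1/\Phi_n^z(\gamma)$. By Lemma \ref{green-convergence},
$$
\Phi_n^z(\gamma) \to h_0^-(z), \qquad z \in \mathbb{H}.
$$
Set $\chi(\beta) = (\beta - i)/(\beta + i)$. For uniformly bounded holomorphic functions, pointwise convergence in $\mathbb{H}$ implies weak-$*$ convergence of the boundary values. Hence, for any bounded measurable set $B \subset \mathbb{R}$,
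\begin{equation}
\label{eq:weak-limit}
\int_B \chi \bigl ( \Phi_n^E(\gamma) \bigr ) \, dE \, \to \, \int_B \chi \bigl ( h_0^-(E) \bigr ) \, dE.
\end{equation}
By additivity, (\ref{eq:weak-limit}) also holds if $\gamma: B \to \mathbb{H}$ is a measurable function of $E$ which takes finitely many values.

\medskip

{\em Step 3. Comparison.} Let $B$ be a bounded measurable subset of $\{ \im h_0^+ > 0 \}$ and $\beta_n(E) = -\overline{h^+_{-n}(E)}$. As $\Phi_n^E$ has real coefficients, $\Phi_n^E(\beta_n(E)) = \beta_0(E)$. In particular, $\beta_n(E) \in \mathbb{H}$ for a.e.~$E \in B$. Write $d = \min (2, d_{\mathbb{H}})$ for the truncated hyperbolic distance, so that $|\chi(\beta) - \chi(\beta')| \le d(\beta, \beta')$. Given $\varepsilon > 0$, choose a function $\gamma: B \to \mathbb{H}$ with finitely many values such that $\int_B d(\gamma, \beta_0) \, dE < \varepsilon$. Since $\Phi_n^E$ is a hyperbolic isometry,
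$$
\int_B \bigl | \chi ( \Phi_n^E(\gamma) ) - \chi(\beta_0) \bigr | \, dE \, \le \, \int_B d(\gamma, \beta_n) \, dE.
$$
By Step 1, the right hand side is less than $\varepsilon$ when $n = n_k$ is large. In view of (\ref{eq:weak-limit}), the integrals of $\chi(h_0^-)$ and $\chi(\beta_0)$ over $B$ differ by at most $\varepsilon$. As $\varepsilon$ and $B$ were arbitrary, $h_0^- = \beta_0$ a.e.~on $\{ \im h_0^+ > 0 \}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{multiplicity-thm}(i)]
Conditioning on the number of ends preserves unimodularity. Let $x = x_0$ be a vertex on the spine. If $h_0^+(E)$ and $h_0^-(E)$ are both real, then so are all the Weyl functions, and $E \notin \Sigma_{\rm ac}$ by (\ref{eq:block}). Hence, for a.e.~$E \in \Sigma_{\rm ac}$, we have $\im h_0^+(E) > 0$ for at least one of the two labellings with $x_0 = x$. By Lemma \ref{reflectionless-lemma} and (\ref{eq:spine-green}), $G(x,x;E)$ is purely imaginary.
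\end{proof}

\section{Spectral multiplicity}
\label{sec:multiplicity}

In this section, we express the multiplicity in terms of ends and complete the proof of Theorem \ref{multiplicity-thm}.

We say that a directed edge $u \to v$ {\em conducts} at the energy $E$ if $\im m_{u \to v}(E) > 0$. By (\ref{eq:recursion}), this happens if and only if $v \to w$ conducts for some $w \ne u$. Consequently, every conducting edge is the first edge of a ray of conducting edges, and all edges which point towards the end of such a ray conduct. We call these ends {\em conducting}.

\begin{lemma}
\label{conducting-lemma}
Let $H$ be an essentially self-adjoint Jacobi operator on a tree. For a.e.~$E$, the multiplicity of the absolutely continuous spectrum at $E$ is equal to the number of conducting ends.
\end{lemma}

\begin{proof}
Represent the absolutely continuous part of $H$ as multiplication by $E$ on a direct integral of Hilbert spaces. For a.e.~$E$, the images of the vectors $\delta_u$ span a dense subspace of the fiber over $E$, and their Gram matrix is $\frac{1}{\pi} \im G(u,v;E)$. The multiplicity is therefore the supremum of $\rank \, \im G|_S$ over finite connected sets $S$, where $G|_S$ is the matrix in (\ref{eq:block}). This matrix is invertible and
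$$
\im G|_S = G|_S \, (\im \Theta_S) \, (G|_S)^*.
$$
Hence, the rank of $\im G|_S$ is the number of vertices at which a conducting edge leaves $S$. This number is at most the number of conducting ends. Conversely, if $S$ is a large ball, then the rays from its center to any $k$ distinct ends leave $S$ at $k$ distinct vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{multiplicity-thm}(ii)]
In view of Lemma \ref{conducting-lemma}, we need to show that almost surely, for a.e.~$E$, if one end conducts, then they all do. By Fubini's theorem, we may fix a typical energy $E$. Whether an edge conducts does not depend on the position of the root, so we may use the conducting ends to define mass transports.

Suppose first that there are at least two conducting ends. Let $T'$ be the subtree formed by the bi-infinite paths which join them. Every edge of $T'$ conducts in both directions. Let each vertex of $T$ send a unit mass to the nearest vertex of $T'$. By (\ref{eq:mtp}) and Lemma \ref{root-lemma}, every vertex receives a finite mass, so the components of $T \setminus T'$ are finite. It follows that every ray eventually lies in $T'$, and all ends conduct.

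Now suppose that there is exactly one conducting end. Define the parent of a vertex to be its neighbour in the direction of this end, and let $Y$ be the set of vertices with infinitely many descendants. Each vertex of $Y$ has its parent in $Y$ and at least one child in $Y$. Sending a unit mass from each vertex of $Y$ to its parent, we see that each vertex of $Y$ has exactly one child in $Y$. Therefore, $T$ has at most two ends. By Lemma \ref{reflectionless-lemma}, if one end of a two-ended tree conducts, then so does the other. Thus, the conducting end is the only end of $T$, a case which is ruled out by Theorem \ref{main-thm}.
\end{proof}

\appendix

\section{An example with singular continuous spectrum}
\label{sec:sc-example}

Aizenman and Warzel \cite{AW} found one-ended trees on which a random Schr\"odinger operator has singular continuous spectrum. In this appendix, we give a unimodular example with no potential.

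\begin{lemma}
There is a one-ended unimodular tree of maximal degree $3$ whose adjacency operator almost surely has purely singular continuous spectrum.
\end{lemma}

Our example is an iterated comb. Let $T_0$ be a single vertex. To form $T_{n+1}$, take a path with $L_n \ge 2$ vertices and join each of them by an edge to the root of its own copy of $T_n$. We call these copies the {\em teeth} and root $T_{n+1}$ at an endpoint of the path. The lengths $L_n$ will be chosen below. The sizes $N_n = |T_n|$ satisfy $N_{n+1} = L_n (N_n + 1)$, so $N_n + 1 \ge 2^{n+1}$. For $k > n$, the proportion of the vertices of $T_k$ which lie in one of the copies of $T_n$ is
\begin{equation}
\label{eq:proportion}
\prod_{j=n}^{k-1} \frac{N_j}{N_j + 1} \, \ge \, 1 - 2^{-n}.
\end{equation}
We also consider the bi-infinite comb $K_n$, obtained by attaching a copy of $T_n$ to each vertex of $\mathbb{Z}$ in the same way.

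\begin{proof}
{\em Step 1. The combs $K_n$ have no eigenvalues.} Let $m_n$ be the Green's function of $T_n$ at its root and $M_L$ be the Green's function of a path with $L$ vertices at an endpoint. By (\ref{eq:recursion}), $M_L$ has degree $L$ and
$$
m_{n+1}(z) = M_{L_n} \bigl ( z + m_n(z) \bigr ).
$$
By induction, $m_n$ has degree $N_n$. As its poles are simple, $T_n$ has $N_n$ distinct eigenvalues and none of its eigenvectors vanishes at the root.

Suppose that $f \in \ell^2(K_n)$ solves the eigenvalue equation with energy $E$. If $E$ is not an eigenvalue of $T_n$, then $f(j-1) + f(j+1) = (E + m_n(E)) f(j)$ for $j \in \mathbb{Z}$. This forces $f$ to vanish on $\mathbb{Z}$, and hence on the teeth. If $E$ is an eigenvalue of $T_n$, then pairing the equation on a tooth with the corresponding eigenvector again shows that $f$ vanishes on $\mathbb{Z}$. The equation at $j \in \mathbb{Z}$ now says that $f$ vanishes at the root of the $j$-th tooth, so it vanishes on the whole tooth. In either case, $f = 0$.

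\medskip

{\em Step 2. Choosing the lengths.} For graphs of maximal degree 3, the spectral measure of the root is supported on $[-3,3]$ and its first $r$ moments are determined by the ball of radius $r$. Moreover, the mass of the largest atom is upper semicontinuous under weak convergence of measures on $[-3,3]$. Since $K_n$ has finitely many vertices up to translation, Step 1 provides an integer $r_n \ge 1$ with the following property: if a rooted graph of maximal degree 3 has the same ball of radius $r_n$ as some vertex of $K_n$, then the atoms of $\mu_o$ have mass at most $2^{-n}$. We set $L_n = 2^{n+1} r_n$.

\medskip

{\em Step 3. The limit.} Let $(T, o)$ be a subsequential local limit of the trees $T_k$ with uniformly chosen roots. It is an infinite unimodular tree of maximal degree 3.

In a copy of $T_n$, at most $3^r$ vertices are within distance $r$ of its root. By (\ref{eq:proportion}), with probability at least $1 - 2^{-n} - 3^r/N_n$, the ball of radius $r$ around the root of $T_k$, $k > n$, lies in a set of $N_n$ vertices which is cut off by a single edge. As this is a local event, the same bound holds for $T$. Letting $n \to \infty$ for each $r$ shows that $T$ has one end.

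A vertex in a copy of $T_{n+1}$ has the same ball of radius $r_n$ as a vertex of $K_n$, unless it belongs to one of the first or last $r_n$ vertices of the path or to their teeth. These exceptions make up a proportion $2^{-n}$ of the copy. By (\ref{eq:proportion}) and Step 2, with probability at least $1 - 2^{1-n}$, the spectral measure of $(T, o)$ has no atom of mass greater than $2^{-n}$. Thus, $\mu_o$ is almost surely continuous. By Lemma \ref{root-lemma}, the adjacency operator has no eigenvalues, while by Theorem \ref{main-thm}, it has no absolutely continuous spectrum.
\end{proof}

\section{An example which is quasi-isometric to a tree}
\label{sec:qi-example}

We now show that Theorem \ref{main-thm} is not a consequence of the large scale geometry of one-ended trees.

\begin{lemma}
There is a unimodular graph of bounded degree which is quasi-isometric to a one-ended tree and whose adjacency operator has absolutely continuous spectrum on $[-2,2]$.
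\end{lemma}

\begin{proof}
Draw the tree $T_k$ from Appendix \ref{sec:sc-example} in the plane and let $(y_j)$ be the closed walk which goes once around it. This walk has length $2(N_k - 1)$ and visits each vertex at most three times. Form a graph $\Gamma_k$ by adding two disjoint cycles $(y_j')$ and $(y_j'')$ of the same length, and joining both $y_j'$ and $y_j''$ to $y_j$. The degrees in $\Gamma_k$ are at most 9.

Let $\Gamma$ be a subsequential local limit of the graphs $\Gamma_k$ with uniformly chosen roots, where we keep track of the tree, the two cycles and the pairing $y_j' \leftrightarrow y_j''$. Then, $\Gamma$ is unimodular and consists of a tree $T$ together with two paired families of bi-infinite paths. The projection $y_j', y_j'' \mapsto y_j$ moves vertices by distance one and does not increase distances, so $\Gamma$ is quasi-isometric to $T$. The projection of a uniform vertex of $\Gamma_k$ has density at most 7 with respect to the uniform measure on $T_k$. Hence, the argument in Step 3 above shows that $T$ has one end.

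Consider the functions in $\ell^2(\Gamma)$ which vanish on $T$ and take opposite values at paired vertices. They form an invariant subspace, on which the adjacency operator of $\Gamma$ acts as a direct sum of copies of the adjacency operator of $\mathbb{Z}$.
\end{proof}

\end{document}
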